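# D = NP: Diophantine representations with solutions of polynomial length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Adleman and Manders that every set in NP is defined by a fixed Diophantine equation with solutions of polynomial bit length. The equation can be chosen so that *all* its solutions have polynomial length and correspond bijectively to the accepting computations of a given machine. The starting point is the device of Matiyasevich and Robinson that exhibits a long linear combination as a single digit of a product.

## 1. Introduction

Let $\mathbb N=\{0,1,2,\dots\}$. For a reduced fraction $u/v$ with $v>0$, put $H(u/v)=\max(|u|,v)$. The *size* of a tuple $x\in\mathbb Q^k$ is
$$\ell(x)=2+\sum_i\log_2H(x_i).$$
For fixed $k$, this is its bit length up to constant factors.

Adleman and Manders [1, 2] introduced the class $\mathbf D$ of sets $S\subseteq\mathbb N^k$ that have a representation
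$$a\in S\iff \exists y\in\mathbb N^m\ \big[P(a,y)=0\ \text{ and }\ y_1,\dots,y_m<2^{q(|a|)}\big].\tag{1}$$
Here $P$ and $q$ are fixed integer polynomials, and $|a|$ is the bit length of $a$. Clearly $\mathbf D\subseteq\mathbf{NP}$. Their conjecture $\mathbf D=\mathbf{NP}$ is the polynomial-time analogue of the Davis–Putnam–Robinson–Matiyasevich theorem.

### Previous results

- Adleman and Manders [2] showed that the graph of exponentiation is in $\mathbf D$; see also Lipmaa [9]. For a general computation of $t$ steps, their bound on the solution is an iterated exponential in $t$.
- Manders and Adleman [10] showed that $\mathbf D$ contains an NP-complete set. This does not settle the conjecture, because $\mathbf D$ was not known to be closed under polynomial-time reductions, or even to contain $\mathbf P$.
- All of $\mathbf{NP}$ is obtained if (1) is extended by suitably bounded universal quantifiers (Kent and Hodgson [7]), or by the operation of bitwise AND (Jones and Matiyasevich [6]).
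- Pollett [13] gave sufficient conditions for $\mathbf D=\mathbf{NP}$. Knop [8] showed that the hierarchy built on $\mathbf D$ interleaves with the polynomial hierarchy.
- A 2026 preprint of OpenAI [12], simplified by Cantone and Omodeo [3], shows that every recursively enumerable set has a *singlefold* representation, meaning one with at most one solution for each input. That theorem does not assert a polynomial bound on the length of the solution.

### New results

**Theorem 1.** *Let $S\subseteq\mathbb N^k$ be decidable in polynomial time. There are an integer polynomial $P(a,y_1,\dots,y_m)$ and a constant $c$ with the following properties. If $a\notin S$, then $P(a,y)=0$ has no solution in $\mathbb N^m$. If $a\in S$, it has exactly one, and this solution satisfies $\ell(y)\le\ell(a)^c$.*

**Theorem 2.** *There are a single integer polynomial $V(e,a,y_1,\dots,y_m)$ of degree at most four and a constant $c$ with the following property. For every nondeterministic one-tape Turing machine, with code $e$, and every input $a\in\mathbb N$, the solutions $y\in\mathbb N^m$ of $V(e,a,y)=0$ are in bijection with the accepting computations on $a$. The solution corresponding to a computation of $t$ steps has size $O_e((\ell(a)+t)^c)$.*

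**Corollary 3.**

*(a) $\mathbf D=\mathbf{NP}$. Moreover, the number of unknowns in (1) can be an absolute constant, and the bound in (1) can be made to hold automatically for every solution.*

*(b) A function $f:\mathbb N\to\mathbb N$ is in $\#\mathbf P$ if and only if $f(a)$ is the number of solutions of a fixed equation $P(a,y)=0$, all of whose solutions have size $\ell(a)^{O(1)}$.*

Theorem 2 also strengthens the singlefold theorem: for a deterministic machine, the unique solution has length polynomial in the input length and running time.

### Method

Matiyasevich and Robinson [11, §3] multiply a coding polynomial by a reversed polynomial of coefficients. The required linear combination becomes one digit of the product, and one existential quantifier isolates that digit. We use this device with a number of terms that grows with the input (§3).

The obstacle is that the device applies only to numbers already known to be values of polynomials with small coefficients. The classical way to certify this uses a binomial coefficient of exponential length. We avoid it in three steps.

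1. A Bézout identity for Legendre polynomials certifies logarithms to high precision. This gives $\binom yN$ and $N!$, where $y$ has polynomial length and $N$ has polynomial magnitude (§4).
2. These allow us to pass between the coefficients of a polynomial and its values (§5).
3. We encode a bit string as a divisor of a product of primes. A congruence and a rounding convert this code into positional notation in any base (§6).

The outside facts used are standard ones about Pell equations, Legendre polynomials, the distribution of primes, and heights on one elliptic curve. They are stated where needed.

## 2. Tame functions

Code a reduced fraction $u/v$ by $(u^+,u^-,v)\in\mathbb N^3$, where $u^\pm=\max(\pm u,0)$.

**Definition.** Let $X\subseteq\mathbb Q^k$ be any set. A function $f:X\to\mathbb Q^l$ is *tame* if there are a fixed finite system of integer polynomial equations and a constant $c$ with the following property. When the code of any $x\in X$ is substituted for the parameters, the system has exactly one solution in natural numbers. This solution has size at most $\ell(x)^c$, and designated coordinates of it form the code of $f(x)$.

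Nothing is required for $x\notin X$. A condition is tame if its characteristic function is tame. A tame function $n:X\to\mathbb N$ is *short* if $n(x)\le\ell(x)^{O(1)}$.

We usually suppress $x$ and speak of tame or short numbers. We often adjoin further parameters to $x$. Tame and short functions remain so on the enlarged domain. Every construction below uses a number of operations that is independent of the input.

**Lemma 4.**

*(a) Tame functions are closed under restriction, tupling, composition, and definition by finitely many tame cases.*

*(b) (Unique choice.) Consider a fixed finite list of conditions on $(x,z)\in X\times\mathbb Q^l$, each tame on the set where its predecessors hold. Suppose that for every $x\in X$ exactly one $z$ satisfies them all, and that $\ell(z)\le\ell(x)^{O(1)}$. Then $x\mapsto z$ is tame.*

*(c) Field operations, comparisons, numerator, denominator, floor, remainder, gcd and modular inverse are tame on their domains.*

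*Proof.* (a) For tupling and composition, conjoin the systems. For cases, multiply the equations of each branch by its $0/1$ selector, and require the unknowns of unselected branches to vanish.

(b) A triple $(u^+,u^-,v)$ is a code exactly when the system
$$u^+u^-=0,\qquad v=s+s'+1,\qquad s(u^++u^-)+v=1+qv$$
is solvable in $\mathbb N$, and then $s,s',q$ are unique. Impose this for each coordinate of $z$. Add the systems for the conditions, and require each output to be $1$. By induction along the list, in any solution each system is applied within its domain. Hence $z$ and all auxiliary unknowns are determined, and they have polynomial size.

(c) For integers, ring operations are immediate. Comparisons and division with remainder need only uniquely determined slack variables. For $b\ge1$, there is a unique pair of integers $(g,s)$ with
$$g\ge1,\quad g\mid a,\quad g\mid b,\quad 0\le s<b/g,\quad sa\equiv g\pmod b.$$
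By (b), this gives gcds and modular inverses. We can therefore reduce fractions, and the remaining assertions follow. ∎

The idea of obtaining a singlefold growth function from elliptic heights is due to [12], as presented in [3]. We prove a variant because we need to bound the whole solution.

**Lemma 5.** *There is a tame $\Gamma:\mathbb N\to\mathbb N$ with $\log_2\Gamma(a)\ge\ell(a)^2$.*

*Proof.* The rational points of $y^2+y=x^3-x$ form an infinite cyclic group generated by $Q_0=(0,0)$; this is curve 37A1 in [4]. Let $h_j$ be the height $H$ of the abscissa of $jQ_0$, with $h_0=1$. By the theory of the canonical height [15, Theorem VIII.9.3], there are $\kappa,c_0>0$ such that
$$|\log h_j-\kappa j^2|\le c_0\qquad(j\in\mathbb Z).$$
Fix an integer $s>2c_0/\kappa$ and put $\rho_j=h_{j+s}/h_j$. Then
$$|\log\rho_j-\kappa(2sj+s^2)|\le2c_0,$$
so $(\rho_j)_{j\in\mathbb Z}$ is strictly increasing. For every sufficiently large integer $b$, there is therefore exactly one $j$ with $\rho_j\le b<\rho_{j+1}$. It is positive, and $j=(\log b)/(2\kappa s)+O(1)$.

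These two inequalities are a tame condition on $b$ and the coordinates of the point $Q=jQ_0$. Indeed, they involve only the heights of $Q$ and three fixed translates of $Q$, and translation is given by rational formulas with finitely many cases. The selected point has size $O((\log b)^2)$. By unique choice, $b\mapsto h_j$ is tame.

Finally, $\log h_j\asymp(\log b)^2$. Take $\Gamma(a)=h_j$ for $b=(a+2)^{c_1}$, where $c_1$ is a sufficiently large fixed integer. ∎

Applying $\Gamma$ a fixed number of times to $\prod_iH(x_i)$ gives a principle that we use throughout:

> Every quantity bounded by $2^{\ell(x)^{O(1)}}$ has a tame integer upper bound.

The quantity itself need not be tame.

**Lemma 6.** *(a) For every $c$, there is a short function $n(x)\ge\ell(x)^c$. (b) If $b$ is a tame rational and $n$ is short, then $b^n$ is tame.*

*Proof.* We use the following classical facts [5, §2]. For $A\ge2$, the solutions in $\mathbb N$ of $\chi^2-(A^2-1)\psi^2=1$ are the pairs given by
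$$\chi_j+\psi_j\sqrt{A^2-1}=(A+\sqrt{A^2-1})^j\qquad(j\ge0).$$
They satisfy $A^j\le\chi_j\le(2A)^j$ and $\psi_j\equiv j\pmod{A-1}$. For integers $b\geq 1$,
$$\chi_j-(A-b)\psi_j\equiv b^j\pmod{2Ab-b^2-1}.\tag{2}$$

Since $\Gamma(A)$ has polynomial size, there is an integer $A_0\ge2$ such that $\Gamma(A)<2^{A-1}$ for all $A\ge A_0$. For such $A$, if $\chi_j\le\Gamma(A)$, then $j\le\log_2\Gamma(A)<A-1$. In that case $j$ is the remainder of $\psi_j$ modulo $A-1$.

(a) Put $A=A_0\prod_iH(x_i)$. Choose the unique Pell solution with
$$\chi\le\Gamma(A)<A\chi+(A^2-1)\psi.$$
If its index is $j$, the right side is $\chi_{j+1}$. By the preceding paragraph, $j$ is tame and short. Also $(j+1)\log_2(2A)>\ell(A)^2$, which gives $j\ge\ell(A)\ge\ell(x)$. Take a fixed power of $j$.

(b) By treating sign, numerator and denominator separately, we may assume that $b$ is a positive integer. Choose a tame $A\ge A_0$ with $A>(2b)^{n+1}$. Then $\chi_n\le(2A)^n\le\Gamma(A)$. Thus $(\chi_n,\psi_n)$ is the unique Pell solution for which $\chi\le\Gamma(A)$ and $\psi$ has remainder $n$ modulo $A-1$. It is tame by unique choice. The modulus in (2) is at least $2A-2>b^n$, so $b^n$ is obtained as a remainder. ∎

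## 3. The Matiyasevich–Robinson device

A family $F=(F_x)_{x\in X}$ of polynomials in $\mathbb Q[T]$ is *moderate* if

- its degree is at most $\ell(x)^{O(1)}$, and
- the least common denominator of its coefficients, and the sum of their absolute values, are at most $2^{\ell(x)^{O(1)}}$.

It is a *tame polynomial* if, in addition, $(x,t)\mapsto F_x(t)$ is tame on $X\times\mathbb Q$.

Sums, products, compositions and short powers of tame polynomials are tame. For short $N$, the geometric sum
$$U_N(T)=1+T+\dots+T^N$$
is tame by its closed form.

Write $[T^m]F$ for the coefficient of $T^m$ in $F$. For $F=\sum f_iT^i$ and $G=\sum g_iT^i$, put $F\odot G=\sum f_ig_iT^i$.

**Lemma 7.** *Let $F$ be moderate. Suppose that $(x,K)\mapsto F_x(K)$ is tame for integers $K\ge K_0(x)$, where $K_0\ge1$ is tame. Then:*

*(a) $[T^m]F$ is tame for every short $m$;*

*(b) $F\odot G$ is tame for every tame polynomial $G$;*

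*(c) $F$ is tame.*

*Proof.* (a) Let $C$ be a tame integer bounding both $\sum|f_i|$ and the common denominator of the $f_i$. Choose a tame integer $K>\max(K_0,2C^3)$. The number $z_m=\sum_{i\ge m}f_iK^{i-m}$ has denominator at most $C$, and
$$\left|\frac{F(K)}{K^m}-z_m\right|\le\frac CK<\frac1{2C^2}.$$
Distinct fractions with denominators at most $C$ differ by at least $C^{-2}$. Hence $z_m$ is tame by unique choice, and so is $f_m=z_m-Kz_{m+1}$.

(b) Let $\Delta$ be a short bound for both degrees, and adjoin a rational parameter $t$. The polynomial $F(T)\,T^\Delta G(t/T)$ satisfies the hypothesis of the lemma, and
$$(F\odot G)(t)=[T^\Delta]\big(F(T)\,T^\Delta G(t/T)\big).$$
Apply (a). Clearly $F\odot G$ is moderate.

(c) Take $G=U_\Delta$ with $\Delta\ge\deg F$. ∎

Thus, to prove that a moderate polynomial is tame, it suffices to evaluate it at large integers.

## 4. Logarithms, binomial coefficients and factorials

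**Lemma 8.** *For short $n\ge1$ and tame rational $w\in(1,2]$, there is a tame rational $\lambda_n(w)$ with $|\lambda_n(w)-\log w|\le2^{-n}$.*

*Proof.* Consider the shifted Legendre polynomials
$$L_n(Z)=\sum_{k=0}^n\binom nk^2Z^k(Z-1)^{n-k}.\tag{3}$$
We use three standard properties [16]: $|L_n|\le1$ on $[0,1]$; $\int_0^1L_n=0$ for $n\ge1$; and
$$(n+1)L_{n+1}=(2n+1)(2Z-1)L_n-nL_{n-1}\qquad(n\ge1).\tag{4}$$
The polynomial $L_n$ is moderate, and
$$L_n(z)=[T^n]\,(1+zT)^n(1+(z-1)T)^n.$$
So $L_n$ is tame by Lemma 7(a).

Put
$$R_n(Z)=\int_0^1\frac{L_n(Z)-L_n(s)}{Z-s}\,ds.$$
Then $R_n$ is moderate, $\deg R_n\le n-1$, and $n!R_n\in\mathbb Z[Z]$. Since $\int_0^1L_n=0$ for $n\geq1$, the $R_n$ also satisfy (4), with $R_0=0$ and $R_1=2$. Induction gives
$$n(R_nL_{n-1}-R_{n-1}L_n)=2.\tag{5}$$

We claim that $R_n$ is tame. Choose a tame integer $C\ge n!$ that bounds the sums of the absolute values of the coefficients of $L_n$ and of $R_n$. Let $K>5C^5$ be an integer parameter. Then
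$$L_n(K)\ge K^n-CK^{n-1}>4C^5K^{n-1}.$$
Consider pairs of rationals $(\rho,\sigma)$, both with denominator at most $C$, such that
$$|\rho|\le CK^{n-1},\qquad n\big(\rho L_{n-1}(K)-\sigma L_n(K)\big)=2.$$
By (5), $(R_n(K),R_{n-1}(K))$ is such a pair. Any two such pairs satisfy
$$nL_n(K)(\rho\sigma'-\rho'\sigma)=2(\rho'-\rho).$$
The right side has absolute value at most $4CK^{n-1}$. If the left side is nonzero, its absolute value is at least $L_n(K)/C^4>4CK^{n-1}$. Hence $\rho=\rho'$, and then $\sigma=\sigma'$. Unique choice and Lemma 7(c) prove the claim.

Now put $z=w/(w-1)\ge2$ and $\lambda_n(w)=R_n(z)/L_n(z)$. Since $\int_0^1ds/(z-s)=\log w$,
$$|L_n(z)\log w-R_n(z)|=\left|\int_0^1\frac{L_n(s)}{z-s}\,ds\right|\le1.$$
By (3), $L_n(z)\ge z^n\ge2^n$, which gives the error bound. ∎

Julia Robinson [14] obtained binomial coefficients as digits of a power. For large $y$, the exact value of $(1+1/K)^y$ is too long for our purposes. Lemma 8 lets us certify its leading digits alone.

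**Lemma 9.** *For short $N$ and tame rational $y$, the polynomial*
$$B_y(T)=\sum_{k=0}^N\binom ykT^k$$
*is tame. Consequently $\binom YN$ is a tame polynomial in $Y$, and $N!$ is tame.*

*Proof.* We may assume $N\ge1$. First let $y$ be a parameter ranging over the positive integers. Put
$$Q(T)=\sum_{k=0}^N\binom ykT^{N-k},$$
which is moderate. Let $K\ge100y^{N+1}$ be an integer parameter. The number $\xi=(1+1/K)^y$, which is used only in the analysis, lies in $(1,2)$. We have
$$0\le K^N\xi-Q(K)\le\sum_{k>N}y^kK^{N-k}\le\frac{2y^{N+1}}K\le\frac1{50}.\tag{6}$$

Choose a short $n$ with $2^n\ge50(y+1)K^N$. We claim that $Q(K)$ is the unique integer $u$ satisfying
$$K^N<u\le2K^N,\qquad K^N\big|\lambda_n(u/K^N)-y\lambda_n(1+1/K)\big|\le\frac1{10}.\tag{7}$$
For $u$ in the stated range, the left side of the last inequality differs by at most $1/50$ from
$$K^N|\log(u/K^N)-\log\xi|.$$
By the mean value theorem, this quantity lies between $\frac12|u-K^N\xi|$ and $|u-K^N\xi|$. So (6) shows that $u=Q(K)$ satisfies (7). Conversely, (7) implies $|u-K^N\xi|\le6/25$, and at most one integer satisfies this. The claim follows.

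By unique choice and Lemma 7(c), $Q$ is tame. Hence so is $B_y(T)=T^NQ(1/T)$.

Next regard a rational $t$ as a parameter. The polynomial $\sum_{k\le N}\binom Ykt^k$ in the variable $Y$ is moderate, and we have just shown that its values at positive integers are tame. By Lemma 7(c) it is tame. This proves the first assertion for all rational $y$.

Finally, $\binom yN=[T^N]B_y$ and $1/N!=[Y^N]\binom YN$. ∎

## 5. Coefficients and values

For short $N$, call a sequence $(a_i)_{0\le i\le N}$ *tame* if $\sum a_iT^i$ is a tame polynomial. The sum of a tame sequence is tame, by evaluation at $1$. Termwise products of tame sequences are tame, by Lemma 7(b).

**Lemma 10.** *A sequence $(a_i)_{0\le i\le N}$ is tame if and only if there is a tame polynomial $f$ with $f(i)=a_i$ for $0\le i\le N$. Consequently, if $(a_i)$ is tame and $g$ is a tame polynomial, then $(g(a_i))$ is tame.*

*Proof.* Suppose that $F=\sum a_iT^i$ is tame. Put
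$$f(Y)=\sum_{i=0}^Na_i\binom Yi\binom{N-Y}{N-i}.$$
At $Y=j\in\{0,\dots,N\}$, the product of the two binomial coefficients is $1$ if $i=j$ and $0$ otherwise. So $f(j)=a_j$. The polynomial $f$ is moderate, and
$$f(y)=[T^N]\big((F\odot B_y)\,B_{N-y}\big).$$
It is tame by Lemmas 7 and 9. In particular, taking $F=U_N(tT)$ gives a tame polynomial $I_t$ with
$$I_t(i)=t^i\qquad(0\le i\le N).\tag{8}$$

For the converse, we first show that $\sum_{i=0}^Nh(i)$ is tame for every tame polynomial $h$. Let $\Delta\ge\deg h$ be short. With $0^0=1$, put
$$s_j=\sum_{i=0}^Ni^j,\qquad \Psi(T)=\sum_{j=0}^\Delta s_jT^{\Delta-j}.$$
The polynomial $\omega(Y)=\binom Y{N+1}$ is tame, and so is the value $\omega'(K)=[T^1]\omega(K+T)$. For integers $K>N+(N+1)^{\Delta+2}$,
$$K^{\Delta+1}\frac{\omega'(K)}{\omega(K)}=\sum_{i=0}^N\frac{K^{\Delta+1}}{K-i}=\Psi(K)+\sum_{i=0}^N\frac{i^{\Delta+1}}{K-i}.$$
The last sum lies in $[0,1)$, so $\Psi(K)$ is the floor of the left side. Since $\Psi$ is moderate, it is tame by Lemma 7(c). Therefore
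$$\sum_{i=0}^Nh(i)=[T^\Delta](h\Psi)$$
is tame.

Now let $f$ be tame, and apply this to $h=fI_t$. It shows that $\sum_if(i)t^i$ is tame. The polynomial $\sum_if(i)T^i$ is moderate, so the sequence $(f(i))$ is tame.

The final assertion follows by using $g\circ f$. ∎

## 6. Subset sums and binary digits

Let $N\ge1$ be short. Let $\mathcal P$ be the set of primes in $(N,2N]$, and let $\Pi$ be their product. Each $p\in\mathcal P$ divides exactly one of $1,\dots,2N$, namely $p$ itself. Every prime occurs in $(2N)!$ with exponent less than $2N$. Hence
$$\Pi=\frac{(2N)!}{\gcd\big((2N)!,\,(N!)^{2N}\big)},$$
and $\Pi$ is tame.

The single condition $d\mid\Pi$ now selects an arbitrary subset of $\mathcal P$. The next proposition sums over that subset. Selecting summands through the Chinese remainder theorem is in the spirit of [10]. The proof also uses a classical way to approximate $1/2$ inside $(0,1)$ by polynomials with integer coefficients. Below, $p$ always denotes a prime.

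**Proposition 11.** *Let $(w_i)_{0\le i\le2N}$ be a tame sequence of integers, and let $d$ be a tame positive divisor of $\Pi$. Then $\sum_{p\mid d}w_p$ is tame.*

*Proof.* Choose a short $m\ge1$ with $2^m>4\sum_i|w_i|$. Put $k=2mN$ and
$$g(Y)=\left(\frac{1-(1-2Y)^k}{2}\right)^m.$$
This is a tame polynomial of degree $km$ with **integer** coefficients.

For $2\le i\le2N$, we have $0\le(1-2/i)^k\le\exp(-2m)$. Bernoulli's inequality gives
$$1\ge2^mg(1/i)\ge1-m\exp(-2m)\ge1-2^{-m}.$$
Hence $\beta=\sum_{p\mid d}w_p\,g(1/p)$ satisfies
$$|\beta|<\frac14,\qquad\Big|2^m\beta-\sum_{p\mid d}w_p\Big|<\frac14.\tag{9}$$
By the second inequality, it suffices to show that $\beta$ is tame and then round $2^m\beta$ to the nearest integer.

Since $\binom{-1}{2N}=1$, the expression
$$J(Y)=\frac1Y\left(1-\binom{Y-1}{2N}\right)$$
is a polynomial. It is tame by Lemmas 9 and 7(c), and $J(i)=1/i$ for $1\le i\le2N$. By Lemmas 10 and 7(b), the sequence $(w_i\,g(J(i)))$ is tame. Summing it and subtracting the term $i=0$ shows that
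$$\alpha=\sum_{i=1}^{2N}w_i\,g(1/i)$$
is tame.

Put $d'=(2N)!/d$, which is coprime to $d$. A modular inverse gives a tame integer $\varepsilon$ with
$$\varepsilon\equiv1\pmod{d^{km}},\qquad\varepsilon\equiv0\pmod{(d')^{km}}.$$
The denominator of $g(1/i)$ divides $i^{km}$. If $i$ is a prime divisor of $d$, then $(\varepsilon-1)g(1/i)\in\mathbb Z$. Every other $i\in\{1,\dots,2N\}$ divides $d'$, and then $\varepsilon g(1/i)\in\mathbb Z$. Therefore
$$\varepsilon\alpha-\beta\in\mathbb Z.$$
By the first inequality in (9), $\beta=\varepsilon\alpha-\lfloor\varepsilon\alpha+\frac12\rfloor$. This is tame. ∎

**Proposition 12.** *For $a=\sum a_i2^i\in\mathbb N$ with $a_i\in\{0,1\}$, the polynomial $\mathrm{Bin}_a(T)=\sum a_iT^i$ is tame in the parameter $a$. Consequently bitwise AND, written $a\wedge b$, is tame on $\mathbb N^2$.*

*Proof.* By the prime number theorem, $|\mathcal P|\ge\sqrt N$ for all large $N$. So we can choose a short $N=N(a)$ with $2^{|\mathcal P|}>a$.

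Apply Proposition 11 with $d=\Pi$ and $w_i=K^i$, where $K$ is a positive integer parameter. Together with Lemma 7(c), it shows that
$$\Theta(T)=\sum_{p\in\mathcal P}T^p$$
is tame. For $0\le i\le2N$, let $r_i=|\{p\in\mathcal P:p<i\}|$. This sequence is tame, because its generating polynomial is
$$(T\,U_{2N}\,\Theta)\odot U_{2N}.$$
Take $I_K$ as in (8), with $2N$ in place of $N$. By Lemma 10, the sequence $K^{r_i}=I_K(r_i)$ is tame.

Adjoin a parameter $d$ ranging over the positive divisors of $\Pi$. Proposition 11 with $w_i=K^{r_i}$, followed by Lemma 7(c), shows that
$$\Phi_d(T)=\sum_{p\mid d}T^{r_p}$$
is tame in the parameters $(a,d)$.

The map $p\mapsto r_p$ is a bijection from $\mathcal P$ onto $\{0,\dots,|\mathcal P|-1\}$. Hence $d\mapsto\Phi_d$ is a bijection from the positive divisors of $\Pi$ onto the polynomials with coefficients in $\{0,1\}$ and degree less than $|\mathcal P|$. So exactly one positive integer $d$ satisfies
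$$d\mid\Pi,\qquad\Phi_d(2)=a.$$
By unique choice, this $d$ is a tame function of $a$. Thus $\mathrm{Bin}_a=\Phi_d$ is tame.

Finally, $a\wedge b=(\mathrm{Bin}_a\odot\mathrm{Bin}_b)(2)$. ∎

## 7. Proofs of the main results

It remains to check a computation using bitwise AND. The idea is standard; compare [6]. We give the details in order to retain uniqueness.

**Proof of Theorem 1.** The map $(a,b)\mapsto(a+b)^2+a$ is injective on $\mathbb N^2$ and can be inverted in polynomial time. We may therefore assume $S\subseteq\mathbb N$.

Fix a deterministic one-tape machine with the following behaviour. When started on the blank cell immediately to the left of a binary string $a_0\cdots a_{n-1}$, it decides whether $\sum a_i2^i\in S$ in time polynomial in $n$.

Write configurations over a finite alphabet $\Sigma$, attaching the state to the scanned cell. Let halting configurations repeat forever. The next content of a cell is then a fixed function $\delta:\Sigma^3\to\Sigma$ of its left neighbour, itself and its right neighbour. Let $\square\in\Sigma$ denote an unscanned blank, and let $q\in\Sigma$ denote a blank scanned in the initial state.

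Given $a$, choose a short $n$ with $a<2^n$. Choose a short $h$ that exceeds the running time on strings of length $n$ by at least $2$. Write the initial configuration as the row
$$\square^h\,q\,a_0\cdots a_{n-1}\,\square^h$$
of width $W=2h+n+1$. Concatenate the rows for times $0,\dots,h$ into a word $c_0\cdots c_{\Lambda-1}$, where $\Lambda=(h+1)W$. The first two and last two cells of every row are $\square$. Hence the rule
$$c_{j+W+1}=\delta(c_j,c_{j+1},c_{j+2})\qquad(0\le j<\Lambda-W-1)\tag{10}$$
also holds across row boundaries. The word is determined by (10), its first row, and $c_W=\square$.

Consider the following conditions on a tuple of natural numbers $(z_\sigma)_{\sigma\in\Sigma}$.

1. We have $\sum_\sigma z_\sigma=2^\Lambda-1$, and $z_\sigma\wedge z_\tau=0$ whenever $\sigma\ne\tau$.

2. Modulo $2^{W+1}$, we have
$$z_q\equiv2^h,\qquad z_1\equiv2^{h+1}a,\qquad z_0\equiv2^{h+1}(2^n-1-a),$$
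and $z_\sigma\equiv0$ for $\sigma\notin\{q,0,1,\square\}$.

3. For all $\sigma_1,\sigma_2,\sigma_3,\tau\in\Sigma$ with $\tau\ne\delta(\sigma_1,\sigma_2,\sigma_3)$,
$$z_{\sigma_1}\wedge\lfloor z_{\sigma_2}/2\rfloor\wedge\lfloor z_{\sigma_3}/4\rfloor\wedge\lfloor z_\tau/2^{W+1}\rfloor=0.$$

This is a fixed finite list of conditions, and each is tame by Lemma 6 and Proposition 12. Condition 1 says that, for some word of length $\Lambda$, the binary digits of each $z_\sigma$ mark the positions of the letter $\sigma$. Condition 2 prescribes the first $W+1$ letters of that word. Condition 3 is (10).

Exactly one tuple satisfies the conditions, and it has polynomial size. By unique choice, it is a tame function of $a$. Moreover, $a\in S$ exactly when $z_\sigma\ne0$ for some letter $\sigma$ carrying the accepting state. So the characteristic function of $S$ is tame on all of $\mathbb N$.

Take a system witnessing this, and add the equation saying that the output is $1$. The sum of the squares of the resulting polynomials is the required $P$. ∎

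**Proof of Theorem 2.** Give each finite computation one canonical transcript, listing its configurations and transitions, and code the transcript as a natural number. For a machine with code $e$, a computation of $t$ steps on input $a$ has a transcript of size $O_e((\ell(a)+t)^2)$.

The set of triples $(e,a,w)$ such that $w$ is the transcript of an accepting computation of machine $e$ on $a$ is decidable in polynomial time. Apply Theorem 1 to this set, and regard $w$ as an additional unknown. This gives the bijection and the size bound.

To reduce the degree, introduce an unknown for each successive product needed to form the monomials. These unknowns are uniquely determined natural numbers of polynomial size. The resulting equations have degree at most two, so their sum of squares has degree at most four. ∎

**Proof of Corollary 3.** Apply Theorem 2 to a nondeterministic machine running in polynomial time, using the pairing polynomial above if the input is a tuple. Every solution then has size $\ell(a)^{O(1)}$, and the number of solutions equals the number of accepting computations. This gives $\mathbf{NP}\subseteq\mathbf D$, the additional assertions in (a), and the forward implication in (b).

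For the reverse inclusion and implication, a nondeterministic machine guesses each tuple within the size bound exactly once and evaluates the polynomial. ∎

## References

[1] L. Adleman and K. Manders, *Computational complexity of decision procedures for polynomials*, Proc. 16th IEEE FOCS (1975), 169–177.

[2] L. Adleman and K. Manders, *Diophantine complexity*, Proc. 17th IEEE FOCS (1976), 81–88.

[3] D. Cantone and E. G. Omodeo, *On the proof of the Diophantine singlefold-ness conjecture: Canonical height quotients and exact witness transfer*, arXiv:2611.38234 (2026).

[4] J. E. Cremona, *Algorithms for Modular Elliptic Curves*, 2nd ed., Cambridge University Press, 1997.

[5] M. Davis, *Hilbert's tenth problem is unsolvable*, Amer. Math. Monthly 80 (1973), 233–269.

[6] J. P. Jones and Yu. V. Matiyasevich, *Register machine proof of the theorem on exponential Diophantine representation of enumerable sets*, J. Symbolic Logic 49 (1984), 818–829.

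[7] C. F. Kent and B. R. Hodgson, *An arithmetical characterization of NP*, Theoret. Comput. Sci. 21 (1982), 255–267.

[8] A. A. Knop, *Diophantine hierarchy*, Zap. Nauchn. Sem. POMI 399 (2012), 109–127.

[9] H. Lipmaa, *On Diophantine complexity and statistical zero-knowledge arguments*, ASIACRYPT 2003, LNCS 2894, 398–415.

[10] K. Manders and L. Adleman, *NP-complete decision problems for binary quadratics*, J. Comput. System Sci. 16 (1978), 168–184.

[11] Yu. Matiyasevich and J. Robinson, *Two universal 3-quantifier representations of recursively enumerable sets*, in Teoriya Algorifmov i Matematicheskaya Logika, Moscow, 1974, 112–123. English translation on arXiv, 2008.

[12] OpenAI, preprint on singlefold Diophantine representations, September 2026. Cited here through [3].

[13] C. Pollett, *On the bounded version of Hilbert's tenth problem*, Arch. Math. Logic 42 (2003), 469–488.

[14] J. Robinson, *Existential definability in arithmetic*, Trans. Amer. Math. Soc. 72 (1952), 437–449.

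[15] J. H. Silverman, *The Arithmetic of Elliptic Curves*, 2nd ed., Springer, 2009.

[16] G. Szegő, *Orthogonal Polynomials*, 4th ed., American Mathematical Society, 1975.
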